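\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremx}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title[Viscosity solutions and the Sinkhorn algorithm]{A viscosity solution approach to the continuum limit of the Sinkhorn algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the limit of the Sinkhorn algorithm when the regularization $\e$ tends to zero and the number of iterations is of order $1/\e$. Formally, the limit solves the second boundary value problem for a parabolic Monge-Amp\`ere equation. This was known only when there is no boundary and the equation has a smooth solution. We prove that the limit exists for every continuous cost and all compactly supported marginals, however they are discretized. For continuous positive densities and the usual geometric costs, we replace the constraint on the image of the gradient by local inequalities, and show that the limit is the unique viscosity solution. Neither convexity of the domains nor the Ma-Trudinger-Wang condition is needed. This answers questions of Berman. For Lipschitz costs, and marginals with a polynomial lower bound on the mass of balls, the error is $O(\sqrt\e\log^2(1/\e))$, and the exponent $1/2$ is optimal.
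\end{abstract}

\maketitle

\section{Introduction}

The Sinkhorn algorithm alternately rescales the rows and the columns of a positive matrix. Since the work of Cuturi~\cite{Cuturi} it has become a standard numerical method for the Optimal Transportation (OT) problem, with applications in imaging, statistics and machine learning. It solves an entropic regularization of the problem, and accuracy requires the regularization parameter $\e$ to be small.

Berman~\cite{Berman} discovered that in this regime the iterates follow a fully nonlinear parabolic partial differential equation (PDE), with $\e$ as the time step. His proof compares the iterates with a smooth solution on a closed manifold. Smooth solutions are known to exist for all time only under restrictive hypotheses, and optimal maps are often discontinuous. Berman left the case of domains with boundary open. In \cite[\S6.1]{Berman} he proposed limits of the iterates as candidates for a weak solution in the absence of the Ma-Trudinger-Wang (MTW) condition, and asked whether they are viscosity solutions.

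This article determines the limit without any regularity theory. Our starting point is the idea of Benamou, Froese and Oberman~\cite{BFO}, who studied finite difference methods for the elliptic problem. They replaced the global constraint on the gradient by a local Hamilton-Jacobi condition, which brings the problem within the theory of monotone schemes and viscosity solutions. We treat the Sinkhorn algorithm as a monotone scheme for the corresponding parabolic problem.

\subsection{The Sinkhorn algorithm and the parabolic Monge-Amp\`ere PDE}
We write $b=-c$ for the negative of the cost. Throughout, we assume that
\begin{equation}\label{A}
\begin{aligned}
&X,Y\text{ are compact metric spaces, and } b\in C(X\times Y),\\
&\mu,\nu\text{ are probability measures with supports }X,Y.
\end{aligned}
\end{equation}
The algorithm is run with probability measures $\mu_\e$ on $X$ and $\nu_\e$ on $Y$ which converge weakly to $\mu$ and $\nu$ as $\e\to0$. They may be finitely supported, or equal to $\mu$ and $\nu$. Set
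\[
Aw(y)=\e\log\int_X e^{(b(x,y)-w(x))/\e}\,d\mu_\e(x),\qquad
Bv(x)=\e\log\int_Y e^{(b(x,y)-v(y))/\e}\,d\nu_\e(y).
\]
The Sinkhorn iterates starting from $u_0\in C(X)$ are
\begin{equation}\label{Sink}
u^\e_k=S^ku_0,\qquad S=B\circ A .
\end{equation}
The operators $A$ and $B$ are smoothed versions of the transforms
\[
w^*(y)=\max_{x\in X}\{b(x,y)-w(x)\},\qquad v^*(x)=\max_{y\in Y}\{b(x,y)-v(y)\}.
\]
We write $\norm{\cdot}$ for the maximum norm.

The connection with transportation is that the measure
\begin{equation}\label{plan}
e^{(b-w-Aw)/\e}\,\mu_\e\otimes\nu_\e
\quad\text{has marginals}\quad e^{(Sw-w)/\e}\mu_\e\ \text{ and }\ \nu_\e .
\end{equation}
Suppose that $X,Y\subset\R^n$, that $b=x\cdot y$, and that $\mu,\nu$ have densities $f,g$. If $u_k^\e\approx u(k\e,\cdot)$, then \eqref{plan} suggests that $u$ is convex in $x$ and that $\nabla u$ transports $e^{\partial_tu}\mu$ to $\nu$. This gives the PDE
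\begin{equation}\label{PMA}\tag{PMA}
f(x)\,e^{\partial_tu}=g(\nabla u)\det D^2u,
\end{equation}
together with the second boundary condition
\begin{equation}\label{BV2}\tag{BV2}
\nabla u(t,X)=Y .
\end{equation}

\subsection{Contributions of this work}
Let $H$ be the signed distance to $\partial Y$, negative inside $Y$. In \cite{BFO}, condition \eqref{BV2} is replaced by $H(\nabla u)=0$ on $\partial X$. We combine this condition with \eqref{PMA} in the single equation
\begin{equation}\label{HJ}\tag{HJ}
\max\left\{f e^{\partial_tu}-g(\nabla u)\det D^2u,\ H(\nabla u)\right\}=0 .
\end{equation}
Subsolutions are tested in the interior of $X$, and supersolutions up to the boundary. When $X$ is convex, we show that $u$ is a supersolution exactly when $u^*$ is an interior subsolution of the problem with $X$ and $Y$ interchanged. In this symmetric form the definition makes sense for nonconvex domains, for general costs, and on manifolds.

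The following statement collects Theorems~\ref{thm:conv}, \ref{thm:visc} and~\ref{thm:rate}.

\begin{theoremx}[Convergence]
Assume \eqref{A}, and let $u_0\in C(X)$.
\begin{enumerate}
\item[(i)] There is a function $u\in C([0,\infty)\times X)$, which does not depend on the choice of $\mu_\e,\nu_\e$, such that $u(0)=u_0^{**}$ and
\[
\lim_{\e\to0}\ \max_{1\le k\le T/\e}\norm{u^\e_k-u(k\e)}=0\quad\text{for every }T>0.
\]
As $t\to\infty$, $u(t)$ converges uniformly to a Kantorovich potential.
\item[(ii)] In the geometric setting of \S\ref{sec:rep}, which includes the squared distance on every closed Riemannian manifold, $u$ is the unique viscosity solution with this initial value, in the sense of Definition~\ref{def:visc}. If moreover $b=x\cdot y$ and $X$ is convex, it is the unique convex viscosity solution of \eqref{HJ}. The target need not be convex or connected.
\item[(iii)] Suppose that $b$ and $u_0$ are Lipschitz, that balls of radius $r\le1$ have mass at least $\kappa r^m$, and that the discretization moves mass a distance at most $\e$. Then
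\[
\norm{u^\e_k-u(k\e)}\le C\,\e\sqrt k\,\log^2(1/\e)\qquad\text{for all }k\ge1,\ \e\le1/2.
\]
\end{enumerate}
\end{theoremx}

\begin{remark}
At time $t=k\e$ the bound in (iii) is $C\sqrt{t\e}\log^2(1/\e)$, in every dimension. Example~\ref{ex:sharp} shows that the power of $\e$ cannot be improved. Thus the first order accuracy which holds for smooth solutions~\cite{Berman} fails in this generality.
\end{remark}

\subsection{Classical and weak solutions of the parabolic problem}
Classical solutions for all time were constructed by Schn\"urer and Smoczyk~\cite{SS} for flows of this type on uniformly convex domains, by Kitagawa~\cite{Kitagawa} for weak MTW costs on uniformly $c$-convex domains, and by Kim, Streets and Warren~\cite{KSW} on closed manifolds under a strong MTW condition. Abedin and Kitagawa~\cite{AK} treated small perturbations of weak MTW costs. These results require smooth data and uniformly $c$-convex initial values which satisfy the boundary condition. The solutions constructed here exist for all time from arbitrary $c$-convex initial values, obey a comparison principle, and agree with the classical ones as long as those exist.

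For the elliptic problem with a convex target, Hamfeldt~\cite{Hamfeldt} combined the equation and the Hamilton-Jacobi condition in a maximum, as in \eqref{HJ}, and used mass balance to show that subsolutions are unique up to constants. We also use mass balance. Parabolic subsolutions are far from unique, since $u-t$ is one whenever $u$ is, so we need the inequalities for both $u$ and $u^*$.

When $X$ is not convex, the ordinary local supersolution inequality can be false for the limit; see Example~\ref{ex:split}. For such domains, and for general costs, our supersolution inequality is imposed on $u^*$. This is the sense in which we answer Berman's question.

\subsection{Relation to previous work}
The closest result is that of Berman~\cite{Berman}, who obtained an $O(\e)$ error for smooth solutions on closed manifolds, when the discretization resolves the length scale $\sqrt\e$. Deb, Kim, Pal and Schiebinger~\cite{DKPS} proved convergence of the marginals, again assuming a regular solution of the PDE. Wang~\cite{Wang} recently found the limit for fixed finite spaces. It is piecewise linear in time, and the error is $O(\e)$ up to logarithms, with constants depending on the finite problem. He left open the regime between his result and Berman's. Part (i) covers fixed finite spaces as well as every joint limit of the mesh size and $\e$.

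Several of our tools are borrowed. The passage from an implicit scheme to an explicit one follows the nonlinear semigroup theory of Crandall and Liggett~\cite{CL}, Brezis and Pazy~\cite{BP} and Kobayashi~\cite{Kobayashi}. The implicit step is an unbalanced transport problem of the kind considered in~\cite{CPSV}. The identification of the limit uses the argument of Barles and Souganidis~\cite{BS}, and the long time argument is related to L\'eger's analysis of the algorithm~\cite{Leger}. The error estimate uses the nonlinear adjoint method of Evans~\cite{Evans}; entropy bounds have been used for vanishing viscosity rates in~\cite{CD}. The main new points are that the implicit Sinkhorn step converges without any regularity, and that the entropy of the adjoint can be controlled by the second moment of the velocity.

\section{Representation of the boundary conditions}

In this section we define viscosity solutions, relate the definition to the signed distance function, and convert the local inequalities into inequalities between measures.

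\subsection{Supporting functions and the distance function}\label{sec:rep}
The transforms reverse order and are nonexpansive, and $w^{**}\le w$, $w^{***}=w^*$. A function $w\in C(X)$ is \emph{$b$-convex} if $w=w^{**}$. Define
\[
\Gamma(w)=\{(x,y)\mid w(x)+w^*(y)=b(x,y)\},\qquad \partial w(x)=\{y\mid (x,y)\in\Gamma(w)\}.
\]
The set $\Gamma(w)$ is compact, and $w$ is $b$-convex if and only if every $\partial w(x)$ is nonempty. The $b$-convex functions share the modulus of continuity of $b$, and they are closed under uniform limits and bounded suprema. For $z,w\in C(X)$, the definition of $w^*$ gives
\begin{equation}\label{contact}
w^*(y)-z^*(y)\ge z(x)-w(x)\qquad\text{for }(x,y)\in\Gamma(z).
\end{equation}
The \emph{reversed problem} is obtained by interchanging $(X,\mu)$ and $(Y,\nu)$.

For the rest of this section we work in the following \emph{geometric setting}. The sets $X,Y$ are compact subsets of smooth $n$-dimensional Riemannian manifolds $M,M'$. Each is the closure of its interior, and has a (possibly empty) boundary of measure zero. The measures have positive densities $f\in C(X)$ and $g\in C(Y)$. The cost is of one of two types:
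\begin{enumerate}
\item[(G1)] $M=M'$ is complete and connected, and $b=-d^2/2$;
\item[(G2)] $b$ is $C^2$ near $X\times Y$, $\det D^2_{xy}b\ne0$ on $X\times Y$, and the maps $y\mapsto\nabla_xb(x,y)$ and $x\mapsto\nabla_yb(x,y)$ are injective on $Y$ and $X$ respectively.
\end{enumerate}
Test functions are always $C^2$. We say that $\phi$ \emph{touches $w$ from above} at a point if $\phi\ge w$ nearby, with equality at the point, and similarly from below.

\begin{lemma}\label{lem:touch}
A $b$-convex function $w$ is locally semiconvex in $\inter X$. If $\phi$ touches $w$ from above at $x\in\inter X$, then $\partial w(x)$ is a single point $y$, which is determined by $x$ and $\nabla\phi(x)$. Moreover $b$ is $C^2$ near $(x,y)$, and
\[
\det D^2_{xy}b(x,y)\neq0,\qquad\nabla\phi(x)=\nabla_xb(x,y),\qquad D^2\phi(x)\ge D^2_{xx}b(x,y).
\]
\end{lemma}

\begin{proof}
If $y\in\partial w(x)$, then $\phi$ touches $b(\cdot,y)-w^*(y)$ from above at $x$. In case (G2) the assertions follow at once. In case (G1) we use two facts from \cite[Proposition 2.5 and \S3]{CMS}. The function $d(\cdot,y)^2$ is locally semiconcave, uniformly for $y$ in a compact set, and its second difference quotients are unbounded below at each point of the cut locus of $y$. The first fact gives semiconvexity. The second shows that $x$ is not in the cut locus of $y$. Hence $b$ is smooth and nondegenerate near $(x,y)$, and $y=\exp_x\nabla\phi(x)$.
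\end{proof}

In the situation of the lemma we define
\[
\MA[\phi](x)=\frac{g(y)}{f(x)}\,\frac{\det\left(D^2\phi(x)-D^2_{xx}b(x,y)\right)}{|\det D^2_{xy}b(x,y)|}.
\]
The parabolic OT equation is $e^{\partial_tu}=\MA[u]$. Transforms of functions of $(t,x)$ are taken at fixed $t$.

\begin{definition}[Viscosity solution]\label{def:visc}
A function $u\in C([0,T)\times X)$ is a \emph{subsolution} if each $u(t)$ is $b$-convex, and
\[
e^{\partial_t\phi}\le\MA[\phi]
\]
at every point of $(0,T)\times\inter X$ where $\phi$ touches $u$ from above. It is a \emph{supersolution} if $u^*$ is a subsolution of the reversed problem. It is a \emph{viscosity solution} if it is both.
\end{definition}

\begin{remark}[Classical solutions]
Let $u\in C([0,T)\times X)$ be $b$-convex in $x$. Suppose it is a $C^2$ solution in the interior, and that $\partial u(t)$ is a diffeomorphism from $\inter X$ onto $\inter Y$. At corresponding points $\partial_tu^*=-\partial_tu$, and the two Jacobians are reciprocal. So $u^*$ is a $C^2$ solution of the reversed equation, as observed in~\cite{Kitagawa}. Since the determinant is monotone on nonnegative matrices, $u$ is a viscosity solution.
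\end{remark}

For the quadratic cost, $b$-convexity is one half of the Hamilton-Jacobi condition.

\begin{lemma}\label{lem:H}
Let $X,Y\subset\R^n$, with $X$ convex, and let $b=x\cdot y$. A convex function $w\in C(X)$ is $b$-convex if and only if $H(\nabla\phi(x))\le0$ whenever $\phi$ touches $w$ from above at $x\in\inter X$.
\end{lemma}

\begin{proof}
Necessity follows from Lemma~\ref{lem:touch}, since $Y=\{H\le0\}$. Conversely, by Alexandrov's theorem $w$ can be touched from above at almost every $x$. At these points $\nabla w(x)$ lies in $Y$ and is the slope of a supporting hyperplane, so $w^{**}(x)=w(x)$. Both functions are continuous, so they agree.
\end{proof}

\subsection{Obliqueness and duality}
In this subsection $X,Y\subset\R^n$, $X$ is convex and $b=x\cdot y$.

\begin{definition}[Viscosity solution of \eqref{HJ}]\label{def:HJ}
Let $u\in C([0,T)\times X)$ be convex in $x$. It is a subsolution of \eqref{HJ} if
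\[
H(\nabla\phi)\le0\quad\text{and}\quad fe^{\partial_t\phi}\le g(\nabla\phi)\det D^2\phi
\]
wherever $\phi$ touches $u$ from above in $(0,T)\times\inter X$. It is a supersolution of \eqref{HJ} if
\[
H(\nabla\phi)\ge0\quad\text{or}\quad fe^{\partial_t\phi}\ge g(\nabla\phi)\det D^2\phi
\]
wherever $\phi$ touches $u$ from below, relative to $(0,T)\times X$, with $D^2\phi>0$.
\end{definition}

At a point $x_0\in\partial X$ the first alternative always holds for a supersolution, which recovers the boundary condition of~\cite{BFO}. To see this, let $\ell(x)=\mathbf n\cdot(x-x_0)$, where $\mathbf n$ is an outward normal, so that $\ell\le0$ on $X$. For all $s,K>0$ the function $\phi+s\ell+K\ell^2$ still touches $u$ from below. If $H(\nabla\phi)<0$, it violates both alternatives when $s$ is small and $K$ is large.

\begin{lemma}\label{lem:dual}
For functions which are convex in $x$, Definitions~\ref{def:visc} and~\ref{def:HJ} give the same subsolutions and the same supersolutions.
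\end{lemma}

\begin{proof}
For subsolutions this is Lemma~\ref{lem:H}. For supersolutions, let $(x_0,y_0)\in\Gamma(u(t_0))$, let $P$ be a positive definite matrix, and put $\theta(t)=\alpha(t-t_0)-K(t-t_0)^2$. The functions
\begin{align*}
\tilde\phi(t,x)&=u(t_0,x_0)+\theta(t)+y_0\cdot(x-x_0)+\tfrac12(x-x_0)\cdot P(x-x_0),\\
\tilde\psi(t,y)&=u^*(t_0,y_0)-\theta(t)+x_0\cdot(y-y_0)+\tfrac12(y-y_0)\cdot P^{-1}(y-y_0)
\end{align*}
are Legendre transforms of each other on $\R^n$. If $H(y_0)<0$, the supersolution inequality for $\tilde\phi$ and the reversed subsolution inequality for $\tilde\psi$ both read
\begin{equation}\label{same}
f(x_0)e^{\alpha}\ge g(y_0)\det P .
\end{equation}

Suppose $u$ is a supersolution of \eqref{HJ}, and $\psi$ touches $u^*$ from above at $(t_0,y_0)$, with $y_0\in\inter Y$. Choose $x_0$ with $(x_0,y_0)\in\Gamma(u(t_0))$. Then $\nabla\psi=x_0$ and $D^2\psi\ge0$ at the touching point. Take $\alpha=-\partial_t\psi$ and $P^{-1}=D^2\psi+\sigma I$, with $\sigma>0$. For large $K$, $\tilde\psi$ touches $u^*$ from above. For $(t,x)$ near $(t_0,x_0)$ with $x\in X$, the point $y=y_0+P(x-x_0)$ lies in $Y$, and
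\[
u(t,x)\ge x\cdot y-u^*(t,y)\ge x\cdot y-\tilde\psi(t,y)=\tilde\phi(t,x).
\]
So \eqref{same} holds, and letting $\sigma\to0$ gives the inequality for $\psi$.

Conversely, suppose $u^*$ is a reversed subsolution, and $\phi$ touches $u$ from below at $(t_0,x_0)$, with $D^2\phi>0$ and $y_0=\nabla\phi\in\inter Y$. Take $\alpha=\partial_t\phi$, $P=D^2\phi-\sigma I>0$ and $K$ large, so that $\tilde\phi$ touches $u$ from below. Then $x_0$ is a strict local maximum of $x\cdot y_0-u(t_0,x)$ on $X$. By convexity it is the only global maximum. Consequently, for $(t,y)$ near $(t_0,y_0)$, the maximum which defines $u^*(t,y)$ is attained near $x_0$, and $u^*\le\tilde\psi$. Again \eqref{same} holds, and we let $\sigma\to0$.
\end{proof}

\begin{example}\label{ex:split}
Convexity of $X$ is needed for the local formulation. Take uniform densities on $X=[-2,-1]\cup[1,2]$ and $Y=[-1,1]$. The OT potential $(|x|-1)^2/2$ is a stationary limit of the iterates, by Theorem~\ref{thm:conv} below. At the boundary point $x=1$ its derivative is $0$, and $H(0)=-1$.
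\end{example}

\subsection{From local inequalities to mass balance}
We return to the general geometric setting. The next lemma is a version of the usual equivalence between viscosity and Alexandrov subsolutions~\cite{Gutierrez}. It does not require the MTW condition, because only tests from above occur.

\begin{lemma}\label{lem:mass}
Let $w$ be $b$-convex and let $r\in C(X)$ be positive. The following are equivalent.
\begin{enumerate}
\item[(a)] $r(x)\le\MA[\phi](x)$ whenever $\phi$ touches $w$ from above at $x\in\inter X$.
\item[(b)] $\int_Er\,d\mu\le\nu(\partial w(E))$ for every relatively open $E\subset X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\partial w(E)$ is $\sigma$-compact, hence measurable.

Assume (a). By Alexandrov's theorem \cite[Chapter 14]{Villani}, there is a Borel set $D\subset\inter X$ of full measure on which $w$ has second order Taylor expansions and $\nabla w|_D$ is differentiable, with derivative $D^2w$. At $x\in D$ we can touch $w$ from above by functions with Hessian $D^2w(x)+\sigma I$, for every $\sigma>0$. So $\partial w(x)$ is a single point $G(x)$, and $G$ is continuous on $D$ because $\Gamma(w)$ is compact. Solving $\nabla w(x)=\nabla_xb(x,G(x))$ locally for $G(x)$ shows that $G$ is differentiable relative to $D$, with
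\[
DG=(D^2_{xy}b)^{-1}(D^2w-D^2_{xx}b).
\]
Letting $\sigma\to0$ in (a) gives $rf\le g(G)|\det DG|$ on $D$. The set $D$ is a countable union of measurable sets on which $G$ is Lipschitz, so the area formula \cite[3.1.8, 3.2.5]{Federer} gives
\[
\int_Er\,d\mu\le\int_Y\#\{x\in D\cap E\mid G(x)=y\}\,d\nu(y).
\]
Almost every $y\in Y$ is an interior point at which $w^*$ can be touched from above. By Lemma~\ref{lem:touch} for the reversed problem, only one $x$ then satisfies $(x,y)\in\Gamma(w)$. So the integrand is almost everywhere at most the indicator of $\partial w(E)$, which proves (b).

Assume (b), let $\phi$ touch $w$ from above at $x_0\in\inter X$, and let $\partial w(x_0)=\{y_0\}$. After adding $\sigma d(\cdot,x_0)^2$, and letting $\sigma\to0$ at the end, we may assume that $\phi>w$ on $N\setminus\{x_0\}$, where $N$ is a small closed ball about $x_0$. For small $\delta>0$ the set $E_\delta=\{x\in N\mid w>\phi-\delta\}$ is open and nonempty. As $\delta\to0$ it shrinks to $x_0$, and $\partial w(E_\delta)$ shrinks to $y_0$.

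Let $y\in\partial w(x)$ with $x\in E_\delta$. The function $b(\cdot,y)-\phi+\delta$ exceeds $w^*(y)$ at $x$, and is at most $w^*(y)$ on $N\setminus E_\delta$. So it has a local maximum at some $x'\in E_\delta$. For small $\delta$ this means that $y=G_\phi(x')$, where $G_\phi$ is the $C^1$ map defined near $x_0$ by $\nabla\phi=\nabla_xb(\cdot,G_\phi)$ and $G_\phi(x_0)=y_0$. Therefore
\[
\int_{E_\delta}rf\,dx\le\nu(G_\phi(E_\delta))\le(g(y_0)+o(1))\int_{E_\delta}|\det DG_\phi|\,dx .
\]
Dividing by the volume of $E_\delta$ and letting $\delta\to0$ proves (a).
\end{proof}

\section{Convergence}

Until \S\ref{sec:visc} we assume only \eqref{A}. In this generality there are no smooth functions on which to check consistency, so we check it on the solutions of an implicit scheme.

\subsection{Monotonicity}
Both $A$ and $B$ reverse order and change the sign of an added constant. Hence $S$ preserves order and commutes with the addition of constants, and all three maps are nonexpansive. Their values have the modulus of continuity of $b$, and oscillation at most $2\norm b$.

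\begin{lemma}\label{lem:laplace}
If $w_\e\to w$ in $C(X)$ as $\e\to0$, then $Aw_\e\to w^*$ and $Sw_\e\to w^{**}$ uniformly.
\end{lemma}

\begin{proof}
We may take $w_\e=w$. Fix $y$ and $\delta>0$, and let $O=\{b(\cdot,y)-w>w^*(y)-\delta\}$. Then
\[
w^*(y)-\delta+\e\log\mu_\e(O)\le Aw(y)\le w^*(y),
\]
and $\liminf\mu_\e(O)\ge\mu(O)>0$. So $Aw\to w^*$ pointwise, and uniformly by equicontinuity. The same argument applies to $B$.
\end{proof}

\subsection{The implicit scheme}
The iteration \eqref{Sink} is the explicit Euler method, with step $\e$, for the equation $\partial_tu=(Su-u)/\e$. The implicit method with step $\lambda>0$ takes $w$ to the solution $z=J^\e_\lambda w$ of
\begin{equation}\label{implicit}
\frac{z-w}\lambda=\frac{Sz-z}\e,\qquad\text{that is,}\qquad z=\frac{\e w+\lambda Sz}{\e+\lambda}.
\end{equation}
By the contraction mapping theorem $J_\lambda^\e$ is well defined. It is order preserving and nonexpansive on $C(X)$.

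\begin{lemma}[Consistency]\label{lem:J}
Let $w\in C(X)$ and $\lambda>0$.
\begin{enumerate}
\item[(a)] There is a unique $b$-convex function $z=J_\lambda w$ such that some coupling of $e^{(z-w)/\lambda}\mu$ and $\nu$ is concentrated on $\Gamma(z)$. Moreover $J^\e_\lambda w\to J_\lambda w$ uniformly as $\e\to0$. In particular, $J_\lambda$ is order preserving and nonexpansive.
\item[(b)] If $q$ is $b$-convex and $\int_Ee^{(q-w)/\lambda}d\mu\le\nu(\partial q(E))$ for all open $E\subset X$, then $q\le J_\lambda w$.
\item[(c)] If $w$ is $b$-convex, then $\norm{J_\lambda w-w}\to0$ as $\lambda\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_\e=J^\e_\lambda w$. By \eqref{implicit}, these functions are equicontinuous and have bounded oscillation. By \eqref{plan} and \eqref{implicit}, the probability measure
\[
\pi_\e=e^{(b-z_\e-Az_\e)/\e}\mu_\e\otimes\nu_\e
\]
has marginals $e^{(z_\e-w)/\lambda}\mu_\e$ and $\nu_\e$. In particular $\min(z_\e-w)\le0\le\max(z_\e-w)$, so $z_\e$ is bounded. Every sequence $\e\to0$ thus has a subsequence along which $z_\e\to z$ uniformly and $\pi_\e\to\pi$ weakly. The marginals of $\pi$ are $e^{(z-w)/\lambda}\mu$ and $\nu$. Since $Sz_\e-z_\e\to0$, Lemma~\ref{lem:laplace} gives $z=z^{**}$. For each $\delta>0$ the density of $\pi_\e$ tends to zero uniformly on the open set $\{b-z-z^*<-\delta\}$. So $\pi$ is concentrated on $\Gamma(z)$.

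Now let $z$ be any function with the property in (a), and let $q$ be as in (b). Put $E=\{q>z\}$ and $F=\{z^*>q^*\}$. By \eqref{contact} on $\Gamma(q)$, we have $\partial q(E)\subset F$. By \eqref{contact} on $\Gamma(z)$, if $(x,y)\in\Gamma(z)$ and $y\in F$, then $x\in E$. Hence
\[
\int_Ee^{(q-w)/\lambda}\,d\mu\le\nu(F)\le\int_Ee^{(z-w)/\lambda}\,d\mu .
\]
It follows that $\mu(E)=0$, and the open set $E$ is empty. Any function with the property in (a) is an admissible $q$, so $z$ is unique. This proves (a) and (b).

For (c), let $z=J_\lambda w$. By \eqref{contact}, $z^*(y)-w^*(y)\le w(x)-z(x)$ on the support of $\pi$. Thus
\[
\int e^{(z-w)/\lambda}d\mu=1,\qquad\int e^{(z^*-w^*)/\lambda}d\nu\le\int e^{(w-z)/\lambda}d\pi=1 .
\]
The functions $z-w$ and $z^*-w^*$ have a modulus of continuity $\omega$ independent of $\lambda$. By compactness, all balls of radius $r$ have mass at least some $m_r>0$, for both $\mu$ and $\nu$. So both functions are at most $\eta=\omega(r)+\lambda\log(1/m_r)$. Taking transforms in $z^*\le w^*+\eta$ gives $z\ge w-\eta$. Let $\lambda\to0$, and then $r\to0$.
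\end{proof}

The next estimate is standard in semigroup theory \cite{CL,Kobayashi}. We include the short proof.

\begin{lemma}\label{lem:CL}
Let $w\in C(X)$ and $V=\norm{Sw-w}/\e$. For all integers $k,j\ge0$,
\[
\norm{S^kw-(J^\e_\lambda)^jw}\le V\sqrt{Q_{k,j}},\qquad Q_{k,j}=(k\e-j\lambda)^2+k\e^2+j\lambda^2 .
\]
\end{lemma}

\begin{proof}
Call the left side $d_{k,j}$. Equation \eqref{implicit} gives $\norm{J_\lambda^\e w-w}\le\lambda V$. Since the maps are nonexpansive, $d_{k,0}\le k\e V$ and $d_{0,j}\le j\lambda V$. For $k,j\ge1$, equation \eqref{implicit} and a direct calculation give
\[
d_{k,j}\le\frac{\e\,d_{k,j-1}+\lambda\,d_{k-1,j}}{\e+\lambda},\qquad
Q_{k,j}=\frac{\e\,Q_{k,j-1}+\lambda\,Q_{k-1,j}}{\e+\lambda}.
\]
The result follows by induction, using concavity of the square root.
\end{proof}

\subsection{Convergence of the iterates}
A \emph{Kantorovich potential} is a $b$-convex function $w$ such that some coupling of $\mu$ and $\nu$ is concentrated on $\Gamma(w)$. By Kantorovich duality \cite[Theorem 5.10]{Villani}, such functions exist, and they are exactly the $b$-convex minimizers of
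\[
\mathcal K(w)=\int w\,d\mu+\int w^*\,d\nu .
\]

\begin{theorem}[Convergence]\label{thm:conv}
Assume \eqref{A}. There are order preserving, nonexpansive maps $U(t)$ of $C(X)$, $t\ge0$, which depend only on $b,\mu,\nu$, with the following properties. For $u_0\in C(X)$, the function $u(t)=U(t)u_0$ is $b$-convex and continuous in $t$, $u(0)=u_0^{**}$, and
\begin{enumerate}
\item[(a)] $\max_{1\le k\le T/\e}\norm{S^ku_0-u(k\e)}\to0$ as $\e\to0$, for every $T>0$;
\item[(b)] $J_\lambda^{\lfloor t/\lambda\rfloor}u(0)\to u(t)$ as $\lambda\to0$, locally uniformly in $t\geq0$;
\item[(c)] $u(t)^*=\widetilde U(t)(u_0^*)$, where $\widetilde U$ belongs to the reversed problem;
\item[(d)] Kantorovich potentials are fixed by $U(t)$, and $u(t)$ converges uniformly to one of them as $t\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose first that $u_0$ is $b$-convex. Fix $\sigma>0$, and let $w_\e=J^\e_\sigma u_0$ and $d_\sigma=\norm{J_\sigma u_0-u_0}$. By Lemma~\ref{lem:J} and \eqref{implicit},
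\[
\norm{w_\e-u_0}\to d_\sigma,\qquad\norm{Sw_\e-w_\e}/\e\to d_\sigma/\sigma .
\]
Also $(J^\e_\lambda)^ju_0\to J_\lambda^ju_0$ for each fixed $\lambda$ and $j$. Applying Lemma~\ref{lem:CL} to $w_\e$, we obtain
\[
\limsup_{\e\to0}\ \sup_{t\le T}\norm{S^{\lfloor t/\e\rfloor}u_0-J_\lambda^{\lfloor t/\lambda\rfloor}u_0}
\le2d_\sigma+\frac{d_\sigma}\sigma\sqrt{\lambda^2+T\lambda}.
\]
By Lemma~\ref{lem:J}(c), the right side tends to zero if we let $\lambda\to0$ and then $\sigma\to0$. So both families are uniformly Cauchy on $[0,T]$, and they have the same limit $u(t)$. The second family consists of $b$-convex functions and does not involve $\mu_\e,\nu_\e$. From $\norm{S^kw_\e-S^lw_\e}\le|k-l|\,\norm{Sw_\e-w_\e}$ we get
\[
\norm{u(t)-u(s)}\le2d_\sigma+|t-s|\,d_\sigma/\sigma\qquad\text{for every }\sigma>0,
\]
so $u$ is continuous.

For general $u_0$, set $U(t)u_0=U(t)u_0^{**}$. Then (a) holds, because
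\[
\norm{S^ku_0-S^{k-1}u_0^{**}}\le\norm{Su_0-u_0^{**}}\to0.
\]
The maps $U(t)$ inherit monotonicity and nonexpansiveness from $S$. Property (c) follows from the identity $AS^k=(AB)^kA$ and Lemma~\ref{lem:laplace}.

For (d), a Kantorovich potential $w$ is fixed by $J_\lambda$, hence by $U(t)$. Let $z_j=J_\lambda^ju(0)$, so that $\norm{z_j-w}\le R:=\norm{u(0)-w}$. Put $r_j=e^{(z_j-z_{j-1})/\lambda}$ and $\Delta_j=\mathcal K(z_j)-\mathcal K(w)\ge0$. Integrating \eqref{contact} against the coupling which defines $z_j$ gives
\[
\mathcal K(q)-\mathcal K(z_j)\ge\int(z_j-q)(r_j-1)\,d\mu\qquad\text{for all }q\in C(X).
\]
Taking $q=w$ gives $\Delta_j\le R\norm{r_j-1}_{L^1(\mu)}$. Taking $q=z_{j-1}$ and using Pinsker's inequality gives
\[
\Delta_{j-1}-\Delta_j\ge\lambda\int(r_j-1)\log r_j\,d\mu\ge\lambda\norm{r_j-1}_{L^1(\mu)}^2 .
\]
Thus $\Delta_j$ is nonincreasing and $j\lambda\Delta_j^2\le R^2\Delta_0$. By (b), $\mathcal K(u(t))\to\min\mathcal K$ as $t\to\infty$. The functions $u(t)$ are bounded and equicontinuous, so they have a limit point $u_\infty$, which is a Kantorovich potential. The quantity $\norm{z_j-u_\infty}$ is nonincreasing in $j$, so $\norm{u(t)-u_\infty}$ is nonincreasing in $t$. It therefore tends to zero.
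\end{proof}

\subsection{Identification of the limit with the viscosity solution}\label{sec:visc}

\begin{theorem}[Existence and comparison]\label{thm:visc}
In the geometric setting, $U(t)u_0$ is a viscosity solution for every $u_0\in C(X)$. If $v$ is a subsolution and $w$ is a supersolution on $[0,T)$, then
\begin{equation}\label{compare}
v(t)\le U(t)v(0),\qquad w(t)\ge U(t)w(0).
\end{equation}
In particular $v(0)\le w(0)$ implies $v\le w$, and the Sinkhorn iterates converge to the unique viscosity solution with initial value $u_0^{**}$. If $b=x\cdot y$ and $X$ is convex, the same statements hold for \eqref{HJ}.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:conv}(c), it is enough to prove the statements about subsolutions. Indeed, applying them to the reversed problem shows that $U(t)u_0$ is a supersolution and that $w(t)^*\le(U(t)w(0))^*$. The latter gives $w(t)\ge w(t)^{**}\ge U(t)w(0)$. The last assertion of the theorem follows from Lemma~\ref{lem:dual}.

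\emph{The limit is a subsolution.} Let $\phi$ touch $u=U(\cdot)u_0$ from above at $(t_0,x_0)$, with $t_0>0$ and $x_0\in\inter X$. We may assume that the maximum of $u-\phi$ is strict. Let $z_j=J_\lambda^ju(0)$. By Theorem~\ref{thm:conv}(b), the maximum of $z_j(x)-\phi(j\lambda,x)$, over $(j\lambda,x)$ in a small fixed compact neighbourhood of $(t_0,x_0)$, is attained at a point $(j\lambda,x_\lambda)$ which tends to $(t_0,x_0)$. The function $z_j$ satisfies condition (b) of Lemma~\ref{lem:mass} with $r=e^{(z_j-z_{j-1})/\lambda}$. Hence
\[
\exp\frac{\phi(j\lambda,x_\lambda)-\phi(j\lambda-\lambda,x_\lambda)}\lambda
\le\exp\frac{z_j(x_\lambda)-z_{j-1}(x_\lambda)}\lambda\le\MA[\phi(j\lambda,\cdot)](x_\lambda).
\]
Every limit point of $\partial z_j(x_\lambda)$ belongs to $\partial u(t_0)(x_0)$, which is a single point by Lemma~\ref{lem:touch}. So we can pass to the limit, and $e^{\partial_t\phi}\le\MA[\phi]$ at $(t_0,x_0)$.

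\emph{Subsolutions lie below the limit.} Fix $T'<T$, and regularize in time only:
\[
v^\delta(t,x)=\max_{0\le s\le T'}\left\{v(s,x)-\frac{(t-s)^2}{2\delta}\right\}.
\]
Each $v^\delta(t)$ is $b$-convex, and $v^\delta\to v$ uniformly on $[0,T']\times X$ as $\delta\to0$. There is $\tau=O(\sqrt\delta)$ such that all maximizers satisfy $|t-s|<\tau$. For $t_j=\tau+j\lambda\le T'-\tau$ define
\[
q_j=v^\delta(t_j)-j\lambda^2/(2\delta).
\]
Let $j\ge1$, let $\phi$ touch $q_j$ from above at $x\in\inter X$, and let $s\in(0,T')$ be a maximizer for $v^\delta(t_j,x)$. Up to an additive constant, the function $(s',x')\mapsto\phi(x')+(t_j-s')^2/(2\delta)$ touches $v$ from above at $(s,x)$. Therefore
\[
e^{(s-t_j)/\delta}\le\MA[\phi](x).
\]
Using the same $s$ as a competitor for $v^\delta(t_{j-1},x)$ gives
\[
q_j(x)-q_{j-1}(x)\le\frac{(t_j-\lambda-s)^2-(t_j-s)^2-\lambda^2}{2\delta}=\lambda\,\frac{s-t_j}\delta .
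\]
So $q_j$ satisfies condition (a) of Lemma~\ref{lem:mass} with $r=e^{(q_j-q_{j-1})/\lambda}$. That lemma and Lemma~\ref{lem:J}(b) give $q_j\le J_\lambda q_{j-1}$. By monotonicity, $q_j\le J_\lambda^jq_0$. Letting $\lambda\to0$, we obtain
\[
v^\delta(\tau+t)\le U(t)v^\delta(\tau)\qquad\text{for }0\le t\le T'-2\tau .
\]
Letting $\delta\to0$ and $T'\to T$ proves \eqref{compare}.
\end{proof}

\section{Error estimates}

We now prove the rate of convergence, and give an example which shows that it is optimal up to logarithms. The geometric setting is not needed.

It is convenient to work with the continuous time iteration
\begin{equation}\label{ode}
\partial_tv=(Sv-v)/\e,\qquad v(0)=u_0 .
\end{equation}
This is an ordinary differential equation in $C(X)$, with a smooth and globally Lipschitz right side. Its solution is the limit of the implicit scheme \eqref{implicit} as $\lambda\to0$. So its flow is nonexpansive, and Lemma~\ref{lem:CL} gives
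\begin{equation}\label{chernoff}
\norm{S^ku_0-v(t)}\le\frac{\norm{Su_0-u_0}}\e\sqrt{(k\e-t)^2+k\e^2}.
\end{equation}

\subsection{Sensitivity to the parameters}
In this subsection the marginals used in $S$ are fixed and denoted by $\mu,\nu$. They need not have full support. We let $\e>0$ and $b\in C(X\times Y)$ be $C^1$ functions of a parameter $s$, and keep $u_0$ fixed. Then the solution $v$ of \eqref{ode} is $C^1$ in $s$. Put
\[
a=\partial_tv,\qquad p=(b-v-Av)/\e,\qquad\xi=\partial_sb-p\,\partial_s\e .
\]
At each time, let $\E$ denote expectation for the triple $(x,y,x')$ with law
\[
e^{p(x,y)+p(x',y)}\,d\mu(x)\,d\nu(y)\,d\mu(x').
\]
This law is symmetric in $x$ and $x'$. By \eqref{plan}, $x$ has law $e^a\mu$. Given $y$, the points $x,x'$ are independent with law $e^{p(\cdot,y)}\mu$. Given $x$, the point $y$ has law $e^{p(x,\cdot)-a(x)}\nu$. A prime on a function means that $x$ is replaced by $x'$.

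\begin{lemma}\label{lem:adjoint}
Fix $s$ and $T$, and let $\Lambda\ge1$. Suppose that $\norm{Su_0-u_0}\le\Lambda\e$, and that $\E[\xi^2\mid x]\le K^2$ and $\E[\xi^2\mid y]\le K^2$ for $0\le t\le T$. Then for every probability density $\zeta_T\le e^\Lambda$ with respect to $\mu$,
\[
\left|\int\partial_sv(T)\,\zeta_T\,d\mu\right|\le3K\Lambda\sqrt{T/\e}.
\]
\end{lemma}

\begin{proof}
The derivative of $A$ at $v$ is $-\E[\,\cdot\mid y]$, and that of $B$ at $Av$ is $-\E[\,\cdot\mid x]$. So the derivative of $S$ at $v$ is the Markov operator $P\varphi=\E[\varphi'\mid x]$. At fixed arguments,
\[
\partial_sA=\E[\xi\mid y],\qquad\partial_sB=\E[\xi\mid x]+a\,\partial_s\e .
\]
We differentiate $\e\,\partial_tv=Sv-v$ in $t$ and in $s$. The terms $a\,\partial_s\e$ cancel, and with $w=\partial_sv$ we find
\begin{equation}\label{linear}
\e\,\partial_ta=Pa-a,\qquad\e\,\partial_tw=Pw-w+\E[\xi-\xi'\mid x],\qquad w(0)=0 .
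\end{equation}
The first equation gives $\norm{a(t)}\le\norm{a(0)}\le\Lambda$.

By approximation, assume that $\zeta_T$ is bounded away from zero. Solve the adjoint equation
\[
\e\,\partial_t\zeta=\zeta-e^aP(e^{-a}\zeta),\qquad\zeta(T)=\zeta_T,
\]
backward in time in $L^\infty(\mu)$. Since $P$ is positive, $\zeta(t)\ge e^{-(T-t)/\e}\zeta_T$. Put $h=e^{-a}\zeta$. By symmetry, for bounded $\varphi$,
\begin{equation}\label{adjoint}
\e\int\varphi\,\partial_t\zeta\,d\mu=\E[h(\varphi-\varphi')]=\tfrac12\E[(h-h')(\varphi-\varphi')].
\end{equation}
In particular $\E h=\int\zeta\,d\mu=1$ at all times. From \eqref{linear} and \eqref{adjoint} we obtain the three identities
\begin{align}
2\e\frac d{dt}\int w\,\zeta\,d\mu&=\E[(h-h')(\xi-\xi')],\label{id1}\\
2\e\frac d{dt}\int\zeta\log\zeta\,d\mu&=\E[(h-h')(\log h-\log h'+a-a')],\label{id2}\\
2\e\frac d{dt}\int a^2\zeta\,d\mu&=-\E[(h+h')(a-a')^2].\label{id3}
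\end{align}
For the last one we used $2a(a'-a)+a^2-(a')^2=-(a-a')^2$.

Let $I=\E[(h-h')^2/(h+h')]$. We have the elementary inequalities
\begin{gather*}
(h-h')(\log h-\log h')\ge\frac{2(h-h')^2}{h+h'},\\
(h-h')(a-a')+\frac{h+h'}4(a-a')^2\ge-\frac{(h-h')^2}{h+h'} .
\end{gather*}
Combining them with \eqref{id2} and \eqref{id3} gives
\[
2\e\frac d{dt}\int\left(\log\zeta-\frac{a^2}4\right)\zeta\,d\mu\ge I .
\]
The entropy $\int\zeta\log\zeta\,d\mu$ is nonnegative at time $0$, and at most $\Lambda$ at time $T$. Hence
\begin{equation}\label{fisher}
\int_0^TI\,dt\le2\e(\Lambda+\Lambda^2/4)\le\tfrac52\,\e\Lambda^2 .
\end{equation}
Finally, conditioning on $x$ and on $y$ respectively,
\[
\E[(h+h')(\xi-\xi')^2]\le4\E[h\xi^2]+4\E[h(\xi')^2]\le8K^2 .
\]
So the right side of \eqref{id1} is at most $K\sqrt{8I}$ in absolute value. Integrating in time and using \eqref{fisher} gives the bound $\sqrt5\,K\Lambda\sqrt{T/\e}$.
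\end{proof}

\subsection{The rate of convergence}

\begin{theorem}[Error estimate]\label{thm:rate}
Assume \eqref{A}, and let $0<\e\le1/2$. Suppose that
\begin{enumerate}
\item[(a)] $u_0$ is $L$-Lipschitz, and $b$ is $L$-Lipschitz in each variable;
\item[(b)] for some $\kappa,m>0$, every ball of radius $r\le1$ in $X$ or $Y$ has mass at least $\kappa r^m$, for $\mu$ or $\nu$ respectively;
\item[(c)] there are couplings of $\mu$ with $\mu_\e$, and of $\nu$ with $\nu_\e$, which are concentrated on pairs of points at distance at most $\e$.
\end{enumerate}
Then, with $C$ depending only on $L,\kappa,m$,
\[
\norm{S^ku_0-U(k\e)u_0}\le C\,\e\sqrt k\,\log^2(1/\e)\qquad\text{for all }k\ge1 .
\]
\end{theorem}

\begin{proof}
Let $\Lambda=C_0\log(1/\e)$, where $C_0$ is large in terms of $L,\kappa,m$. Let $w$ be $L$-Lipschitz. Restricting the integral in $Aw(y)$ to a ball of radius $2\e$ about a maximizer of $b(\cdot,y)-w$ gives
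\begin{equation}\label{qlaplace}
0\le w^*-Aw\le\e\left(4L+\log\frac1{\kappa\e^m}\right)\le\Lambda\e .
\end{equation}
The same holds for $B$, and therefore $\norm{Sw-w^{**}}\le\Lambda\e$. These bounds are valid for both the exact and the discretized marginals. In particular $\norm{S^ku_0-S^ku_0^{**}}\le2\Lambda\e$ for $k\ge1$. So we may assume that $u_0$ is $b$-convex, and then $\norm{Su_0-u_0}\le\Lambda\e$.

Let $v^\e$ solve \eqref{ode} with the marginals $\mu,\nu$, and let $\hat v^\e$ solve it with $\mu_\e,\nu_\e$. Both are $L$-Lipschitz in $x$, since by Duhamel's formula they are averages of $u_0$ and of values of $S$.

\emph{Removing the regularization.} We apply Lemma~\ref{lem:adjoint} with the regularization itself as the parameter, ranging over $[\e/2,\e]$. If $C_0$ is large, the same $\Lambda$ serves on the whole interval. Here $\xi=-p$. We have $|a|\le\Lambda$, and $p\le\Lambda$ by \eqref{qlaplace}. If $e^q$ is a probability density with respect to a probability measure and $q\le R$, then $\int q^2e^q\le R^2+1$, because $q^2e^q\le1$ for $q\le0$. Taking $q=p$ and $q=p-a$ gives
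\[
\E[p^2\mid y]\le\Lambda^2+1,\qquad\E[p^2\mid x]\le2\Lambda^2+2(4\Lambda^2+1).
\]
So we can take $K=4\Lambda$. Let $\zeta_T$ be the normalized indicator of a ball of radius $\e$ with arbitrary centre $x_0$. By (b), $\zeta_T\le e^\Lambda$. Integrating over the parameter, and using the Lipschitz bound to pass from the average to the value at $x_0$, we obtain
\[
\norm{v^\e(T)-v^{\e/2}(T)}\le C\sqrt{T\e}\,\log^2(1/\e)+2L\e .
\]
By \eqref{chernoff} and Theorem~\ref{thm:conv}, $v^\e(T)\to U(T)u_0$ as $\e\to0$. Summing over $\e,\e/2,\e/4,\dots$ therefore gives
\begin{equation}\label{step1}
\norm{v^\e(T)-U(T)u_0}\le C\sqrt{T\e}\,\log^2(1/\e)+C\e .
\end{equation}

\emph{Removing the discretization.} Replace $X$ by the space of pairs $(x,\hat x)$ with $d(x,\hat x)\le\e$, equipped with the coupling of $\mu$ and $\mu_\e$ from (c). Do the same for $Y$. On these spaces consider \eqref{ode} with initial value $u_0(x)$ and with
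\[
b_s=(1-s)\,b(x,y)+s\,b(\hat x,\hat y),\qquad0\le s\le1 .
\]
For $s=0$ the solution is $v^\e(t,x)$. For $s=1$ it is within $L\e$ of $\hat v^\e(t,\hat x)$, because the initial values $u_0(x)$ and $u_0(\hat x)$ differ by at most $L\e$. Now $|\xi|=|\partial_sb_s|\le2L\e$, and consequently $\norm{Su_0-u_0}\le(\Lambda+4L)\e$ for all $s$. Apply Lemma~\ref{lem:adjoint} with $K=2L\e$, with $\Lambda+4L$ in place of $\Lambda$, and with the same density $\zeta_T(x)$ as before. Integrating in $s$ gives
\begin{equation}\label{step2}
\norm{v^\e(T)-\hat v^\e(T)}\le C\sqrt{T\e}\,\log(1/\e)+C\e .
\end{equation}

Finally, \eqref{chernoff} gives $\norm{S^ku_0-\hat v^\e(k\e)}\le\Lambda\e\sqrt k$. Adding this to \eqref{step1} and \eqref{step2}, with $T=k\e$, completes the proof.
\end{proof}

\subsection{Mapping an interval to itself}

\begin{example}\label{ex:sharp}
Let $X=Y=[0,1]$, let all marginals be Lebesgue measure, and take $b=-|x-y|$ and $u_0(x)=x$. Theorem~\ref{thm:rate} applies. The diagonal lies in $\Gamma(u_0)$, so $u_0$ is a Kantorovich potential and $U(t)u_0=u_0$. We claim that for small $\e$, with $N=\lceil1/\e\rceil$,
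\[
\max_{k\le N}\norm{u_k^\e-u_0}>\delta:=\sqrt\e/20 .
\]
\end{example}

\begin{proof}
Suppose not. Fix $k<N$, and write $w=u_k^\e$ and $r=e^{(u^\e_{k+1}-u_k^\e)/\e}$. The functional $F(q)=\int_0^1(q+Aq)\,dx$ is convex, and by \eqref{plan} its gradient at $w$ is $1-r$. Also
\[
q(y)+Aq(y)=\e\log\int_0^1e^{(-|x-y|+q(y)-q(x))/\e}\,dx .
\]
The function $w$ is $1$-Lipschitz, so $\beta=u_0-w$ is nondecreasing, and $|\beta|\le\delta$. Let $l=\e/\delta=20\sqrt\e$. For $y\ge l$, restricting the integral to $[y-l,y]$ gives
\[
w(y)+Aw(y)\ge\e\log l-(\beta(y)-\beta(y-l)).
\]
For $y<l$, the Lipschitz bound gives $w(y)+Aw(y)\ge\e\log(\e/4)$. Hence, for small $\e$,
\[
F(w)\ge\e\log l-2\delta l+l\e\log(\e/4)\ge\e\log l-3\e .
\]
Let $s=2e^4\delta<1$. The function $(1-s)w$ is $(1-s)$-Lipschitz, so
\[
F((1-s)w)\le\e\log(2\e/s)=\e\log l-4\e .
\]
By convexity of $F$,
\[
\int_0^1w(1-r)\,dx\ge\e/s=200e^{-4}\delta>3\delta .
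\]
Since $|w-x|\le\delta$, $\int|1-r|\,dx\le2$ and $1-r\le-\log r$, it follows that
\[
\delta<\int_0^1x(1-r)\,dx\le\frac1\e\int_0^1x\,(u_k^\e-u_{k+1}^\e)\,dx .
\]
Summing over $0\le k<N$ gives $N\delta<\delta/(2\e)$, which is a contradiction.
\end{proof}

\section{Conclusions}
The Sinkhorn algorithm was shown to have a unique continuum limit for every continuous cost and all compactly supported marginals. No relation between the mesh size and the regularization is required. The limit exists for all time and converges to a Kantorovich potential.

For continuous positive densities, the limit was characterized by local differential inequalities. With the quadratic cost and a convex source, these are the parabolic Monge-Amp\`ere equation and the Hamilton-Jacobi boundary condition of~\cite{BFO}. Writing the boundary condition in terms of the transform $u^*$ extended the characterization, together with the comparison principle, to nonconvex domains and to costs which violate the MTW condition.

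The error estimate is optimal up to logarithms in the class of Lipschitz costs. We do not know whether the logarithms can be removed, or whether a better exponent holds for the quadratic cost when the optimal map is discontinuous.

\end{document}
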